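\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\g}{\mathfrak g}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\pr}{pr}

\begin{document}
\title{A Darboux theorem over the integers\\ for local systems on 3-manifolds}
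\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In characteristic zero, moduli schemes of local systems on a closed oriented 3-manifold are locally critical loci, by the Darboux theorem of Brav, Bussi and Joyce. We show that this fails over $\Z$, and find the normal form that replaces it. \'Etale locally, at every prime, these schemes are defined by Nahm's equations
$1-z_i=(-1)^{B_{ii}}\prod_jz_j^{B_{ij}}$, for a symmetric integer matrix $B$. The same holds for Hilbert schemes of points on threefolds.

At odd primes we prove the converse: every singularity of Nahm's equations occurs on the $\SL_2$-character scheme of a closed hyperbolic 3-manifold. This classifies the singularities of these moduli schemes in odd residue characteristic.

The normal form implies that $p\notin\m^p$ in the local ring at a closed point of characteristic $p$. Thus every mod $p$ representation of the fundamental group of a compact orientable 3-manifold lifts to an Artinian ring in which $p\ne0$, and components which exist only in characteristic $p$ are never reduced.
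\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Pantev, To\"en, Vaqui\'e and Vezzosi \cite{PTVV} constructed $-1$-shifted symplectic structures on derived moduli spaces of sheaves on a Calabi--Yau 3-fold, and of local systems on a closed oriented 3-manifold $M$. Brav, Bussi and Joyce \cite[Th.~5.18]{BBJ} proved that a derived scheme with such a structure is locally a critical locus. Their theorem underlies cohomological Donaldson--Thomas theory, and the same local model is used in the $\SL(2,\mathbb C)$ Floer homology of Abouzaid and Manolescu \cite{AbMa}.

These results are in characteristic zero. But the scheme $\Hom(\pi_1M,\GL_n)$ is defined over $\Z$, and its local rings at closed points control the lifting of mod $p$ representations of $\pi_1M$. The aim of this paper is to determine these rings.

The answer is not `critical loci over $\Z$'. For every odd $p$ we will exhibit a local ring of a character scheme which is not a critical locus, and a critical locus which is not a local ring of any character scheme. The correct local models are the {\it Nahm schemes\/} $Y_B$, defined by
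\begin{equation}\label{eq:nahm}
1-z_i=(-1)^{B_{ii}}\prod_{j=1}^Nz_j^{B_{ij}},\qquad i=1,\ldots,N,
\end{equation}
for $B$ a symmetric $N\times N$ integer matrix. In \cite{BBJ} a local model depends on an arbitrary function. Here the function is always a sum of dilogarithms and a quadratic form in logarithms, and the only datum is $B$.

Our first main result, Theorem \ref{thm:loc}, says that $\Hom(\pi_1M,\GL_n)$ is \'etale locally isomorphic to a Nahm scheme, for all $n$, at all primes, and at all representations, reducible or not. It also covers character schemes of irreducible representations, and Hilbert schemes of points on threefolds. It rests on an abstract Darboux theorem, Theorem \ref{thm:darboux}, which characterizes the local rings of Nahm schemes by a condition in algebraic $K$-theory.

Our second main result, Theorem \ref{thm:p}, is a restriction with no counterpart in characteristic zero. In the local ring $(A,\m)$ at a closed point of characteristic $p$,
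\[
p\notin\m^p.
\]
So $A$ is never an $\F_p$-algebra, and a mod $p$ representation with unobstructed deformations in characteristic $p$ lifts modulo $p^2$. The exponent is sharp: for odd $p$, a finite extension of the base discrete valuation ring occurs as $A$ if and only if its ramification index is less than $p$.

Our third main result, Theorem \ref{thm:conv}, is the converse of the first. If $p$ is odd and prime to $n\ge2$, every germ of a Nahm scheme at a point of characteristic $p$ is a germ of the $\SL_n$-character scheme of a closed oriented hyperbolic 3-manifold. At odd primes, therefore, there are no further local restrictions.

Equations similar to \eqref{eq:nahm} arise from ideal triangulations of cusped 3-manifolds, by Neumann and Zagier \cite{NeZa}. For their origin in Nahm's work see \cite{Zagi}; our signs are those of \cite{GSWZ}. We do not use triangulations. The idea that character varieties of 3-manifolds are Lagrangian for a class in $K_2$ comes from \cite{CCGLS,FoGo,DGG}. Congruences for dilogarithmic potentials were studied by Schwarz, Vologodsky and Walcher \cite{SVW}, and the congruence we use involves the finite logarithm of \cite{Kont}. In the proof of the converse we follow Sawin and Wood \cite{SaWo}, who fix a class in the third homology of a finite group and remove unwanted cohomology by surgery.

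Kapovich and Millson \cite{KaMi} showed that all singularities over $\mathbb Q$ occur, up to smooth factors, for closed 3-manifolds when orientability is not required. Character varieties in characteristic $p$ are studied in \cite{GaTi,PaPo}. For $p=2$ our second result says that every representation lifts modulo $4$. Scavia \cite{Scav} recently proved this for Galois groups of global fields, and for generalized quaternion groups, which are 3-manifold groups. For odd $p$ lifts modulo $p^2$ need not exist; De Clercq \cite{DeCl} gives an example with $p=3$ on the 3-torus.

We note three limits of the paper. Our statements concern classical schemes, not derived enhancements. We do not treat sheaves of positive dimension on Calabi--Yau 3-folds. And we do not prove the converse at $p=2$.

Section \ref{s2} collects background. The abstract Darboux theorem is proved in \S\ref{s3} and applied to moduli schemes in \S\ref{s4}. Section \ref{s5} proves that $p\notin\m^p$, and \S\ref{s6} proves the converse.
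\medskip

\noindent{\bf Conventions.} Throughout, $p$ is a prime, $k=\overline{\F}_p$, and $\cO$ is the strict henselization of $\Z_{(p)}$. A bar denotes the image in the residue field $k$. We write $[z]\in\cO$ for the Teichm\"uller lift of $z\in k$. The group $K_2$ is written additively. Manifolds are connected.

\section{Background from algebra}\label{s2}

\subsection{Germs and small extensions}

\begin{dfn}
A {\it germ\/} is the strict henselization $A$ of a scheme of finite type over $\Z$ at a $k$-point. Morphisms of germs are local and induce the identity on $k$. A germ is {\it smooth\/} if it is the henselization of $\cO[x_1,\ldots,x_d]$ at $(p,x_1,\ldots,x_d)$. We put
\[
T(A)=\Der(A,k),\qquad A^\flat=\{z\in A:z,\,1-z\in A^\times\}.
\]
For a derivation $v$ with values in $k$ and a unit $u$, we put $\chi_v(u)=v(u)/\bar u$.
\end{dfn}

Two pointed schemes have isomorphic germs exactly when they have a common \'etale neighbourhood. In a scheme of finite type over $\Z$ every point specializes to a closed point, so germs determine the \'etale local structure everywhere.

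Every germ is a quotient of a smooth germ, and morphisms from a smooth germ lift along surjections of henselian local rings. Every unit of $A$ is an $m$th power if $p\nmid m$. As $k$ is infinite, every unit is a product of two elements of $A^\flat$.

A {\it model\/} of $A$ is a finitely generated subring $A_0\subset A$ whose strict henselization at the given point is $A$. Then $\Der(A_0,k)=T(A)$. Any finite subset of $A$ lies in a model, namely the image of a suitable \'etale neighbourhood. We can take the model to be generated by elements of $A^\flat$: adjoin a general root of unity $\zeta\in\cO$ of order prime to $p$, and replace each generator $u$ by $u+\zeta$.

A {\it small extension\/} of $A$ is a surjection of local rings $A'\to A$ with kernel $k$. Write $A=P/I$ with $P$ a smooth germ. Each $e\in\Hom_P(I,k)$ gives a small extension
\[
A_e=(P\oplus k)/\{(x,-e(x)):x\in I\},
\]
and every small extension is of this form. The map $P\to A_e$ restricts to $e$ on $I$. The extension $A_e$ splits if and only if $e$ extends to a derivation $P\to k$.

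\begin{lem}\label{lem:iso}
Let $R\to A$ be a surjection of germs with $T(A)=T(R)$. Suppose that every small extension of $A$ to which $R\to A$ lifts is split. Then $R\to A$ is an isomorphism.
\end{lem}

\begin{proof}
Otherwise, by Nakayama's lemma, some quotient $A'$ of $R$ is a small extension of $A$. It is split, so $\dim T(R)\ge\dim T(A')=\dim T(A)+1$.
\end{proof}

\subsection{The group $K_2$ of a local ring}

Let $R$ be a local ring with residue field $k$, so that $K_2(R)=H_2(\SL(R),\Z)$. The symbol $\{a,b\}$ is the class of the torus with holonomies $\diag(a,a^{-1},1)$ and $\diag(b,1,b^{-1})$. We use two theorems on local rings with infinite residue field, due to van der Kallen \cite{vdK2} and Nesterenko and Suslin \cite{NeSu}.
\begin{itemize}
\item[(K1)] The symbol map $R^\times\ot R^\times\to K_2(R)$ is onto, with kernel generated by the $(1-z)\ot z$ for $z\in R^\flat$. We have $\{a,b\}=-\{b,a\}$ and $\{-a,a\}=0$.
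\item[(K2)] The map $H_2(\GL_n(R),\Z)\to H_2(\GL(R),\Z)$ is an isomorphism for $n\ge2$.
\end{itemize}

For derivations $v,w:R\to k$, define a homomorphism $\kappa\mapsto\omega_\kappa(v,w)$ from $K_2(R)$ to $k$ by
\[
\omega_{\{a,b\}}(v,w)=\chi_v(a)\chi_w(b)-\chi_w(a)\chi_v(b).
\]
This is the value of the 2-form ${\rm d}\log\kappa$ on $v,w$. The formula $c_v(g)=v(g)\bar g^{-1}$ defines a 1-cocycle on $\GL_n(R)$ with values in $\mathfrak{gl}_n(k)$. We use the same name for its pullbacks. Let $\Sigma$ be a closed oriented surface, and let $\sigma:\pi_1\Sigma\to\SL_n(R)$ have class $[\sigma]\in K_2(R)$. Then
\begin{equation}\label{eq:cup}
\omega_{[\sigma]}(v,w)=\int_\Sigma\tr(c_v\cup c_w).
\end{equation}
Indeed, both sides are homomorphisms on $H_2(\SL(R),\Z)$, and they agree on the tori which define symbols.

\begin{lem}\label{lem:stab}
If $n\ge2$ and every unit of $R$ is an $n$th power, then $H_2(\SL_n(R),\Z)=K_2(R)$.
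\end{lem}

\begin{proof}
The group $\GL_n(R)=\SL_n(R)\rtimes R^\times$ is generated by $\SL_n(R)$ and scalars, so $R^\times$ acts trivially on the homology of $\SL_n(R)$. Also $\SL_n(R)$ is perfect. The Hochschild--Serre spectral sequence therefore identifies $H_2(\SL_n(R))$ with the kernel of $H_2(\GL_n(R))\to H_2(R^\times)$. The same description holds for $\SL(R)$. Now apply (K2).
\end{proof}

\section{A Darboux theorem over $\Z$}\label{s3}

\subsection{Nahm schemes and $K$-critical germs}

\begin{dfn}
Let $B$ be a symmetric $N\times N$ integer matrix. On the scheme $U_N=\Spec\Z[z_i^{\pm1},(1-z_i)^{-1}:1\le i\le N]$ define units
\[
F_i=(-1)^{B_{ii}}(1-z_i)^{-1}\prod_jz_j^{B_{ij}}.
\]
The {\it Nahm scheme\/} $Y_B\subset U_N$ is defined by $F_1=\cdots=F_N=1$. A germ of some $Y_B$ is a {\it Nahm germ}.
\end{dfn}

Over $\mathbb C$ we have $F_i=\exp(z_i\,\partial W/\partial z_i)$, for the multivalued potential
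\[
W=\sum_i{\rm Li}_2(z_i)+\tfrac12\sum_{i,j}B_{ij}\log z_i\log z_j+\pi\sqrt{-1}\sum_iB_{ii}\log z_i.
\]

At a $k$-point of $U_N$, we identify a tangent vector $v$ with $(\chi_v(z_i))_i\in k^N$. Then $\chi_v(F_i)=(Hv)_i$, where
\[
H=B+\diag\bigl(\bar z_i/(1-\bar z_i)\bigr)
\]
is a symmetric matrix over $k$, the {\it Hessian}. At a point of $Y_B$, the tangent space is $\Ker H$.

Next we define the structure which replaces the shifted symplectic form, or the d-critical structure of Joyce \cite{Joyc}. Let $A=P/I$ with $P$ a smooth germ. The ring
\[
D=P\times_AP=\{(x,y)\in P\times P:x-y\in I\}
\]
is local with residue field $k$, and has projections $\pr_1,\pr_2:D\to P$. Each $v\in T(A)$ gives a derivation $D\to A\to k$. Each $e\in\Hom_P(I,k)$ gives a derivation $\partial_e(x,y)=e(x-y)$. For $\kappa\in K_2(D)$, put
\[
\theta_\kappa(e,v)=\omega_\kappa(\partial_e,v).
\]

\begin{dfn}\label{def:kcrit}
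A pairing $\theta:\Hom_P(I,k)\times T(A)\to k$ {\it detects obstructions\/} if $A_e$ splits whenever $\theta(e,-)=0$. We call $A$ {\it $K$-critical\/} if, for some presentation $A=P/I$, there is $\kappa\in K_2(D)$ with $\pr_{1*}\kappa=\pr_{2*}\kappa=0$ such that $\theta_\kappa$ detects obstructions.
\end{dfn}

\begin{lem}\label{lem:symb}
Such a $\kappa$ exists if and only if there is $\tau=\sum_ja_j\ot b_j$ in $(1+I)\ot P^\times$ such that $\sum_j\{a_j,b_j\}=0$ in $K_2(P)$ and the pairing
\[
\theta_\tau(e,v)=\sum_je(a_j-1)\chi_v(b_j)
\]
detects obstructions.
\end{lem}

\begin{proof}
The group $D^\times$ is the product of $(1+I)\times\{1\}$ and the diagonal copy of $P^\times$. By (K1), any $\kappa$ is a sum $\sum_j\{(a_j,1),(b_j,b_j')\}$ with $a_j\in1+I$, plus a class coming from the diagonal. That class is the image of $\pr_{2*}\kappa$. If it vanishes, then $\pr_{1*}\kappa=\sum_j\{a_j,b_j\}$ and $\theta_\kappa=\theta_\tau$. Conversely, given $\tau$, take $\kappa=\sum_j\{(a_j,1),(b_j,b_j)\}$.
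\end{proof}

The following abstract Darboux theorem is proved in \S\ref{s32}.

\begin{thm}\label{thm:darboux}
A germ is $K$-critical if and only if it is a Nahm germ.
\end{thm}

\subsection{Proof of Theorem \ref{thm:darboux}}\label{s32}

Suppose first that $A$ is a germ of $Y_B$. Let $P$ be the germ of $U_N$ at the same point, and take $\tau=\sum_iF_i\ot z_i$. By (K1),
\[
\sum_i\{F_i,z_i\}=\sum_iB_{ii}\{-z_i,z_i\}=0.
\]
If $\theta_\tau(e,-)=0$, the vector $(e(F_i-1))_i$ is orthogonal to $\Ker H$. As $H$ is symmetric, this vector equals $Hw$ for some $w\in T(P)$. Then $w$ extends $e$, so $A_e$ splits.

Conversely, let $A=P/I$ and $\tau=\sum_ja_j\ot b_j$ be as in Lemma \ref{lem:symb}. We consider pairs $(z,B)$, with $z\in(P^\flat)^N$ and $B$ a symmetric integer matrix. Write $z^\nu=\prod_iz_i^{\nu_i}$ for $\nu\in\Z^N$. Call $(z,B)$ a {\it chart\/} if
\[
F_i(z)\in1+I\ \text{ for all $i$},\qquad\sum_iF_i(z)\ot z_i=\tau\ \text{ in }(1+I)\ot P^\times.
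\]
To {\it stabilize\/} $(z,B)$ by $u\in P^\flat$ is to append $u,1-u$ to $z$, and a diagonal block $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ to $B$. The two new values $F_i(z)$ equal $1$, so this takes charts to charts. There are four steps.
\smallskip

\noindent{\bf Step 1: charts exist.}

\noindent By (K1), we can write $\sum_ja_j\ot b_j=\sum_l\pm(1-w_l)\ot w_l$ in $P^\times\ot P^\times$, with $w_l\in P^\flat$. Define $z$ and a diagonal matrix $B^0$ as follows. For a minus sign put $z_l=w_l$ and $B^0_{ll}=0$. For a plus sign put $z_l=w_l^{-1}$ and $B^0_{ll}=1$. In both cases $F^0_l(z)=(1-w_l)^{-1}$, so
\begin{equation}\label{eq:tens}
\sum_ja_j\ot b_j=\sum_iF_i^0(z)\ot z_i.
\end{equation}
This identity already holds in $P^\times\ot\Lambda$, for some finitely generated subgroup $\Lambda\subset P^\times$ containing the $b_j$. After stabilizing, we may suppose that $\Lambda$ is the group generated by the $z_i$.

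Write $b_j=z^{\beta_j}$, and let $\epsilon_i$ be the standard basis of $\Z^N$. By right exactness of the tensor product, \eqref{eq:tens} gives
\[
\sum_ja_j\ot\beta_j=\sum_iF_i^0(z)\ot\epsilon_i+\sum_rc_r\ot\nu_r\quad\text{in }P^\times\ot\Z^N,
\]
where $c_r\in P^\times$ and $z^{\nu_r}=1$. After stabilizing again, and extending all vectors by zero, we may write $c_r=z^{\gamma_r}$. Put
\[
B=B^0+\sum_r\bigl(\nu_r\gamma_r^{\sf T}+\gamma_r\nu_r^{\sf T}\bigr).
\]
The diagonal entries have changed by even numbers. Hence
\[
F_i(z)=F_i^0(z)\prod_rc_r^{\nu_{ri}}=\prod_ja_j^{\beta_{ji}},
\]
and $(z,B)$ is a chart.
\smallskip

\noindent{\bf Step 2: make the tangent space of $A$ visible through monomials.}

\noindent By stabilizing, arrange that the images of the $z_i$ generate a model of $A$, say $A_0=\Z[z_1,\ldots,z_N]/(f_1,\ldots,f_d)$. Then $T(A)$ embeds in $\Ker H$. We will stabilize further so that the following holds.
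\begin{itemize}
\item[$(*)$] If $x\in\Ker H$ and $\nu\cdot x=0$ for all integer vectors $\nu$ with $z^\nu\in1+I$, then $x\in T(A)$.
\end{itemize}

Write $f_j=f_j^+-f_j^-$, where $f_j^\pm$ are sums of monomials with coefficient $1$, repetitions being allowed. Choose a root of unity $\eta\ne1$ in $\cO$, of order prime to $p$, such that $\eta$ plus any partial sum of any $f_j^\pm$ is a unit of $A$. Each $f_j^\pm$ then gives a chain of units from $\eta$ to $\eta+f_j^\pm$. Its steps have the form $t'=t+y$, with $y$ a monomial. For each step put $s=t/t'$, so that $1-s=y/t'$. Stabilize by $\eta$, and by a lift to $P$ of each $s$.

Let $x$ be as in $(*)$ for the new chart. It defines a homomorphism $\chi$ to $k$ from the subgroup of $A^\times$ generated by the coordinates. This subgroup contains all terms of all the chains. Put $\delta(u)=\bar u\chi(u)$. On the block belonging to $s$, the equation $Hx=0$ says that $\delta(s)+\delta(1-s)=0$. This is equivalent to
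\begin{equation}\label{eq:add}
\delta(t')=\delta(t)+\delta(y).
\end{equation}
The chains for $f_j^+$ and $f_j^-$ have the same first term and the same last term in $A$. So the derivation $z_i\mapsto\delta(z_i)$ of the polynomial ring kills $f_j$, and defines $v\in\Der(A_0,k)=T(A)$.

Now $\chi=\chi_v$ on the old coordinates. Both vanish on $\eta$, which has order prime to $p$, and hence on $1-\eta$. By \eqref{eq:add} they agree along the chains, and so on every $s$ and $1-s$. Thus $x=v$, which proves $(*)$.
\smallskip

\noindent{\bf Step 3: reduce to $\Ker H=T(A)$.}

\noindent Suppose $\Ker H\ne T(A)$. By $(*)$ there is $\nu$ with $z^\nu\in1+I$ which is not orthogonal to $\Ker H$. Equivalently, $\nu$ is not in the image of $H$. Stabilize by a root of unity $\zeta\in\cO$ of order $m>1$ prime to $p$, placed in position $N+1$. Then add $m(\nu\epsilon_{N+1}^{\sf T}+\epsilon_{N+1}\nu^{\sf T})$ to $B$.

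As $\zeta^m=1$, the only value $F_i(z)$ which changes is $F_{N+1}(z)$, which becomes $z^{m\nu}\in1+I$. Since $z^{m\nu}\ot\zeta=0$, we again have a chart. Put $c=\bar\zeta/(1-\bar\zeta)$. A vector $(x,y_1,y_2)$ lies in the kernel of the new Hessian when
\[
Hx+my_1\nu=0,\qquad cy_1+y_2+m\,\nu\cdot x=0,\qquad y_1+c^{-1}y_2=0.
\]
The first equation forces $y_1=0$ and $Hx=0$. The others then give $y_2=0$ and $\nu\cdot x=0$. So the dimension of the kernel drops by one. Property $(*)$ still holds, as derivations kill $\zeta$. After finitely many such moves $\Ker H=T(A)$.
\smallskip

\noindent{\bf Step 4: the chart gives an isomorphism.}

\noindent Let $Q$ and $R$ be the germs of $U_N$ and $Y_B$ at $\bar z$. The chart gives a morphism $Q\to P$, which induces $R\to A$. This is surjective, as the image contains a model of $A$. By Step 3 we have $T(A)=T(R)$.

Suppose $R\to A$ lifts to $A_e$. The maps $Q\to P\to A_e$ and $Q\to R\to A_e$ differ by a derivation $w\in T(Q)$. Evaluating on $F_i-1$ gives $e(F_i(z)-1)=(Hw)_i$. Therefore
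\[
\theta_\tau(e,v)=v^{\sf T}Hw=0\quad\text{for all }v\in T(A)=\Ker H.
\]
Hence $A_e$ splits. By Lemma \ref{lem:iso} we have $R\cong A$, which proves the theorem.

\section{Darboux forms for moduli schemes}\label{s4}

\subsection{The first main result}

Let $M$ be a closed oriented 3-manifold. Over $\Z[1/n]$, the group $\PGL_n$ acts freely on the open subscheme of absolutely irreducible representations in $\Hom(\pi_1M,\SL_n)$. We call the quotient $X_n(M)$ the {\it character scheme}. Its points in a strictly henselian local ring are conjugacy classes of representations, and its tangent space at $\bar\rho$ is $H^1(M,\mathfrak{sl}_n(k))$.

\begin{thm}\label{thm:loc}
Every germ of each of the following is a Nahm germ:
\begin{itemize}
\item[\bf(i)] $\Hom(\pi_1M,\GL_n)$ over $\Z$;
\item[\bf(ii)] $\Hom(\pi_1M,\SL_n)$ and $X_n(M)$ over $\Z[1/n]$;
\item[\bf(iii)] $\Hilb^n(Z)$, for $Z$ smooth and quasi-projective of relative dimension $3$ over $\Z$.
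\end{itemize}
\end{thm}

The theorem is proved in \S\ref{s42}. The argument is modelled on the following integral version of \cite[Cor.~5.21]{BBJ}.

\begin{prop}
Let $S$ be smooth over $\Z$, and let $\kappa\in K_2(S)$ be such that ${\rm d}\log\kappa$ is symplectic. Let $L_1,L_2\subset S$ be smooth closed subschemes of half the relative dimension, with $\kappa|_{L_i}=0$. Then every germ of $L_1\cap L_2$ is a Nahm germ.
\end{prop}

\begin{proof}
Write the germ as $A=P/I$. Let $R,R_1,R_2$ be the germs of $S,L_1,L_2$ at the same point. Lift the maps $R_i\to A$ to $R_i\to P$. Together they give $R\to D$, and the image of $\kappa$ in $K_2(D)$ is killed by both projections.

If $\theta_\kappa(e,-)=0$, then $\partial_e\in T(R)$ is symplectically orthogonal to $T(A)=T(R_1)\cap T(R_2)$. So $\partial_e=w_1-w_2$ with $w_i\in T(R_i)$. Subtract $w_i$ from the map $R_i\to P\to A_e$. The two resulting maps agree on $R$, so they split $A_e\to A$. Now apply Theorem \ref{thm:darboux}.
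\end{proof}

\subsection{Proof of Theorem \ref{thm:loc}}\label{s42}

Let $G$ be $\GL_n$, or $\SL_n$ with $p\nmid n$. The trace form on its Lie algebra $\g$ over $k$ is nondegenerate. In each case the germ $A$ carries a representation $\rho:\pi_1M\to G(A)$ with two properties.
\begin{itemize}
\item[(V1)] The map $T(A)\to H^1(M,\g)$, $v\mapsto[c_v]$, is onto.
\item[(V2)] If $\rho$ lifts to a small extension of $A$, that extension splits.
\end{itemize}
In (i) and (ii) these follow from the moduli interpretation. In (iii), \'etale coordinates at the points of the support reduce us to $Z=\mathbb G_m^3$. A point of $\Hilb^n(\mathbb G_m^3)$ over a local ring is a rank $n$ representation of $\Z^3$ with a cyclic vector. Any lift of a cyclic vector is cyclic, so (V1) and (V2) hold with $M$ the 3-torus.

Write $A=P/I$, and choose a Heegaard splitting $M=M_1\cup_\Sigma M_2$. The groups $\pi_1M_i$ are free, so $\rho$ lifts to $\rho_i:\pi_1M_i\to G(P)$. On the surface we obtain
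\[
\sigma=(\rho_1,\rho_2):\pi_1\Sigma\longrightarrow G(D).
\]
Write $c_e$ for the pullback of $c_{\partial_e}$ by $\sigma$. The images of $\rho_1,\rho_2$ in $G(A_e)$ satisfy
\begin{equation}\label{eq:diff}
\rho_1=(1+c_e)\rho_2\quad\text{on }\pi_1\Sigma,
\end{equation}
where $k$ is identified with the kernel of $A_e\to A$.
\smallskip

\noindent{\bf Step 1: construction of $\kappa$.}

\noindent We claim that there is $\kappa\in K_2(D)$, killed by both projections, with
\begin{equation}\label{eq:theta}
\theta_\kappa(e,v)=\int_\Sigma\tr(c_e\cup c_v).
\end{equation}
For $G=\SL_n$ take $\kappa=[\sigma]$. Its projections vanish since $\Sigma$ bounds $M_1$ and $M_2$, and \eqref{eq:theta} is \eqref{eq:cup}.

For $G=\GL_n$, the class $[\sigma\oplus\det\sigma^{-1}]$ is killed by both projections. Its pairing is \eqref{eq:theta} plus the extra term $\int_\Sigma\tr c_e\cup\tr c_v$. It suffices to find a class $\kappa_0$, killed by both projections, whose pairing is this extra term.

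Choose standard generators $r_i,s_i$ of $\pi_1\Sigma$, with the $r_i$ bounding discs in $M_2$. The class
\[
\kappa_1=\sum_i\{\det\sigma(r_i),\det\sigma(s_i)\}
\]
has the required pairing, and $\pr_{2*}\kappa_1=0$. Since $\prod_i[r_i,s_i]=1$ in the free group $\pi_1M_1$, the tensor $\sum_ir_i\ot s_i$ is symmetric in $H_1(M_1,\Z)^{\ot2}$. Let $(t_{jl})$ be its matrix in a basis $h_j$. By (K1),
\[
\pr_{1*}\kappa_1=\{u,-1\},\qquad u=\det\rho_1\Bigl(\sum_jt_{jj}h_j\Bigr).
\]
The diagonal of a symmetric matrix over $\F_2$ is orthogonal to its kernel, and so lies in its image. Hence $\sum_jt_{jj}h_j$ lies in the span of the $r_i$ modulo $2$. Therefore $u$ is a square times some $a\in1+I$, and $\{u,-1\}=\{a,-1\}$. Derivations kill $-1$, so $\kappa_0=\kappa_1-\{(a,1),-1\}$ has the required properties.
\smallskip

\noindent{\bf Step 2: the pairing detects obstructions.}

\noindent Let $L_i$ be the image of $H^1(M_i,\g)$ in $H^1(\Sigma,\g)$. By Poincar\'e--Lefschetz duality, $L_i=L_i^\perp$. By (V1) and the Mayer--Vietoris sequence, the classes $[c_v]$ fill $L_1\cap L_2$.

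Suppose $\theta_\kappa(e,-)=0$. By \eqref{eq:theta}, $[c_e]$ lies in $(L_1\cap L_2)^\perp=L_1+L_2$. Absorbing a coboundary, we can write $c_e=c_1-c_2$, with $c_i$ a cocycle on $\pi_1M_i$. By \eqref{eq:diff}, the representations $(1-c_i)\rho_i:\pi_1M_i\to G(A_e)$ agree on $\pi_1\Sigma$. By van Kampen's theorem they define a lift of $\rho$, so $A_e$ splits by (V2).

Thus $A$ is $K$-critical, and Theorem \ref{thm:darboux} completes the proof.

\section{An arithmetic restriction on Nahm germs}\label{s5}

\subsection{The second main result, and applications}

\begin{thm}\label{thm:p}
Let $(A,\m)$ be a Nahm germ with residue characteristic $p$. Then $p\notin\m^p$.
\end{thm}

We prove this in \S\ref{s52}. It has the following consequences for 3-manifold groups.

\begin{cor}\label{cor:lift}
Let $M$ be a compact orientable $3$-manifold, possibly with boundary. Let $X=\Hom(\pi_1M,\GL_n)$, and let $\bar\rho\in X(k)$.
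\begin{itemize}
\item[\bf(a)] The representation $\bar\rho$ lifts to an Artinian local ring in which $p\ne0$ and the $p$th power of the maximal ideal is zero.
\item[\bf(b)] If $X\ot\F_p$ is smooth at $\bar\rho$, then $\bar\rho$ lifts to $\cO/p^2$.
\item[\bf(c)] If $p=2$, then $\bar\rho$ lifts to $\cO/4$.
\item[\bf(d)] Every irreducible component of $X$ supported in characteristic $p$ is generically non-reduced.
\end{itemize}
\end{cor}

\begin{proof}
Let $(A,\m)$ be the germ of $X$ at $\bar\rho$. If $M$ is closed then $p\notin\m^p$, by Theorems \ref{thm:loc} and \ref{thm:p}. Otherwise extend $\bar\rho$ to the double of $M$, using the folding map. Restriction of representations gives a local homomorphism from $A$ to the germ for the double, so again $p\notin\m^p$.

For (a), use $A/\m^p$. For (d), a general closed point of a generically reduced component in characteristic $p$ would have $p=0$ in $A$.

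Write $A=P/I$ with $T(P)=T(A)$, so that $I\subset(p)+\m_P^2$. In (b) we have $I\subset(p)$ and $p\notin I$, so $I\subset p\m_P$. In (c) we have $2\notin I+\m_P^2$, so $I\subset\m_P^2$. In both cases, setting the coordinates of $P$ to zero gives a morphism $A\to\cO/p^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:p}}\label{s52}

Define a homomorphism $o:\cO^\times\to k$ by $u\equiv[\bar u](1+p\,o(u))$ modulo $p^2$. Thus $o(-1)$ is $0$ for odd $p$, and $1$ for $p=2$. For $r\ge1$ put
\[
\ell_r(z)=\Bigl(z\frac{\rm d}{{\rm d}z}\Bigr)^{r-1}\frac z{1-z}.
\]

\begin{lem}\label{lem:cong}
For $z\in k\setminus\{0,1\}$ we have $o(1-[z])^p=\ell_{p-1}(z)$.
\end{lem}

\begin{proof}
Let $y^p=z$. Then $[1-z]\equiv(1-[y])^p$ modulo $p^2$. For odd $p$, the binomial theorem gives
\[
1-[z]\equiv[1-z]+p\sum_{j=1}^{p-1}[y]^j/j\pmod{p^2}.
\]
Hence $o(1-[z])^p=(1-z^p)^{-1}\sum_{j=1}^{p-1}z^j/j$. This rational function has expansion $\sum_{j\ge1}j^{p-2}z^j$, so it equals $\ell_{p-1}(z)$. For $p=2$ the same method gives $o(1-[z])=(y+z)/(1+z)$, whose square is $z/(1+z)$.
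\end{proof}

Let $A$ be the germ of $Y_B$ at $\bar z$, and let $(Q,\mathfrak n)$ be the germ of $U_N$ there. We work in $Q'=Q/(\mathfrak n^p+p\mathfrak n)$. In this ring the logarithm series, truncated after degree $p-1$, is a homomorphism on $1+\mathfrak n$. The elements $t_i=\log(z_i/[\bar z_i])$ are coordinates:
\[
Q'=\cO[t_1,\ldots,t_N]\big/\bigl(p^2,\,pt_1,\ldots,pt_N,\,(t_1,\ldots,t_N)^p\bigr).
\]
The elements $\log F_i$ generate the same ideal as the $F_i-1$. Taylor's formula gives
\[
\log F_i=p\,o_i+\sum_jB_{ij}t_j+\sum_{r=1}^{p-1}\ell_r(\bar z_i)\frac{t_i^r}{r!},\qquad o_i=B_{ii}\,o(-1)-o(1-[\bar z_i]).
\]
By Lemma \ref{lem:cong} and Wilson's theorem, the coefficient of $t_i^{p-1}$ is $o_i^p$. When $p=2$ this coefficient includes $B_{ii}$, which is where the sign in \eqref{eq:nahm} is needed. The powers $t_i^r$ with $r\le p-2$ can be integrated over $k$, and $B$ is symmetric. So there is a polynomial $\Phi\in k[t_1,\ldots,t_N]$, with no terms of degree less than $2$, such that
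\begin{equation}\label{eq:key}
\log F_i=p\,o_i+\frac{\partial\Phi}{\partial t_i}+o_i^p\,t_i^{p-1}.
\end{equation}

Suppose $p\in\m^p$. Then $p=\sum_i\xi_i\log F_i$ for some $\xi_i\in Q'$. We use the same letters for polynomials over $k$ representing the $\xi_i$ modulo $p$. Setting $t=0$, and separately reducing modulo $p$, we find
\begin{equation}\label{eq:two}
\sum_i\xi_i(0)\,o_i=1,\qquad\sum_i\xi_i\Bigl(\frac{\partial\Phi}{\partial t_i}+o_i^p\,t_i^{p-1}\Bigr)\equiv0\mod(t)^p.
\end{equation}

Choose polynomials $t_i(s)\in s\,k[s]$ with $t_i'(s)\equiv\xi_i(t(s))$ modulo $s^{p-1}$. Solving for their coefficients only requires division by $1,\ldots,p-1$. Substitute them in the second equation of \eqref{eq:two}. Since $\partial\Phi/\partial t_i$ vanishes at the origin, we obtain
\[
\frac{\rm d}{{\rm d}s}\Phi(t(s))+\Bigl(\sum_i\xi_i(0)\,o_i\Bigr)^ps^{p-1}\equiv0\mod s^p.
\]
In characteristic $p$ a derivative has no term in $s^{p-1}$. This contradicts the first equation of \eqref{eq:two}, and proves the theorem.

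\subsection{Examples}

In these examples $p$ is odd. The first shows that the exponent in Theorem \ref{thm:p} is sharp.

\begin{ex}\label{ex:dvr}
We show that $\cO[p^{1/r}]$ is a Nahm germ for $1\le r\le p-1$. The case $r=1$ is trivial, so let $r\ge2$. Let $P$ be the germ of $\mathbb G_m$ at $b=1$. For $\eta_1,\ldots,\eta_d\in k\setminus\{0,1\}$ put
\[
a=\prod_l\frac{1-[\eta_l]b}{[1-\eta_l]}.
\]
Symbols with a Teichm\"uller entry vanish in $K_2(P)$, since $P^\times$ is $m$-divisible for $p\nmid m$. Thus $\{a,b\}=\sum_l\{1-[\eta_l]b,[\eta_l]b\}=0$.

The reduction of $a$ modulo $p$ can be any polynomial in $b$ with value $1$ at $b=1$ and nonzero value at $b=0$. Put $t=\log b$, and choose this polynomial to have logarithm $t^r+t^{p-1}$ modulo $t^p$. By Lemma \ref{lem:cong}, the coefficient of $t^{p-1}$ equals $o(a(1))^p$, as in \eqref{eq:key}. It is nonzero, so $a(1)-1$ is $p$ times a unit.

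Therefore $A=P/(a-1)$ is a discrete valuation ring with $A/pA=k[t]/t^r$. It is a tame extension of $\cO$ of degree $r$, so $A\cong\cO[p^{1/r}]$. We have $T(A)=T(P)$, and the pairing $e(a-1)\chi_v(b)$ detects obstructions. Now apply Lemma \ref{lem:symb} and Theorem \ref{thm:darboux}.

For $r=p-1$ this germ is not the critical locus of a function on a smooth $\cO$-scheme, and its special fibre is not a critical locus over $k$. Otherwise, splitting off the nondegenerate quadratic part of the function would give $f\in k[[t]]$ with $(f')=(t^{p-1})$, which is impossible.
\end{ex}

\begin{ex}\label{ex:pr}
Let $P$ be the germ of the affine line at $x=0$. Put $I=(p^r)$ and $A=P/I$. This is the critical locus of $p^rx$. For $r=1$ it is not a Nahm germ, by Theorem \ref{thm:p}. We show that it is one for all $r\ge2$.

We use Dennis--Stein symbols $\langle a,b\rangle$, defined when $1-ab$ is a unit \cite[\S III.5]{Weib}. They are skew-symmetric, and satisfy
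\[
\langle a,bc\rangle=\langle ab,c\rangle+\langle ac,b\rangle,\qquad
{\rm d}\log\langle a,b\rangle=-\frac{{\rm d}a\wedge{\rm d}b}{1-ab}.
\]
For a proper ideal $J$, the kernel of $K_2(P)\to K_2(P/J)$ is generated by the $\langle a,b\rangle$ with $a\in J$.

The first relation gives $\langle x,p^r\rangle=r\langle y,p\rangle$, where $y=p^{r-1}x$. As $r\ge2$, we have $y^2\in\m_PI$. So in $K_2(P/\m_PI)$ the class $\langle y,p\rangle$ is the image of $\langle\varepsilon,p\rangle\in K_2(\Z_{(p)}[\varepsilon])$, where $\varepsilon^2=0$. That element lies in the kernel of the map to $K_2(\Z_{(p)})$. By \cite{vdK1} this kernel is $\Omega^1_{\Z_{(p)}/\Z}=0$, since $p$ is odd.

Hence $\langle x,p^r\rangle=\sum_j\pm\langle a_j,b_j\rangle$ in $K_2(P)$, with $a_j\in\m_PI$. The class
\[
\kappa=\bigl\langle(x,x),(p^r,0)\bigr\rangle-\sum_j\pm\bigl\langle(a_j,0),(b_j,b_j)\bigr\rangle\in K_2(D)
\]
is killed by both projections, and $\theta_\kappa(e,v)=e(p^r)v(x)$ detects obstructions.
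\end{ex}

\section{The converse to the Darboux theorem}\label{s6}

\subsection{The third main result, and applications}

\begin{thm}\label{thm:conv}
Let $p$ be odd, let $n\ge2$ be prime to $p$, and let $A$ be a Nahm germ with residue characteristic $p$. Then $A$ is a germ of $X_n(M)$, for some closed oriented hyperbolic $3$-manifold $M$.
\end{thm}

The proof occupies \S\ref{s62} and \S\ref{s63}. Together with Theorems \ref{thm:darboux} and \ref{thm:loc}, it gives the classification.

\begin{cor}
For a germ $A$ with odd residue characteristic, the following are equivalent:
\begin{itemize}
\item[\bf(i)] $A$ is a germ of $\Hom(\pi_1M,\GL_n)$, for some $n$ and some closed oriented $3$-manifold $M$;
\item[\bf(ii)] $A$ is a germ of $X_2(M)$, for some closed oriented hyperbolic $3$-manifold $M$;
\item[\bf(iii)] $A$ is $K$-critical;
\item[\bf(iv)] $A$ is a Nahm germ.
\end{itemize}
\end{cor}

Theorem \ref{thm:p} and Examples \ref{ex:dvr} and \ref{ex:pr} now give the following.

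\begin{cor}
Let $p$ be odd, and consider germs of $X_2(M)$ for closed oriented hyperbolic $3$-manifolds $M$.
\begin{itemize}
\item[\bf(a)] A discrete valuation ring finite over $\cO$ occurs if and only if its ramification index is less than $p$.
\item[\bf(b)] The germ of the affine line over $\Z/p^r$ occurs if and only if $r\ge2$.
\item[\bf(c)] Some germs which occur are not critical loci, even after reduction modulo $p$.
\end{itemize}
\end{cor}

\subsection{A group whose first cohomology is $T(A)$}\label{s62}

From now on $p$ is odd, $p\nmid n$, and $\g=\mathfrak{sl}_n(k)$. Write $x_\alpha(a)$ for the elementary matrix attached to a root $\alpha$.

\begin{prop}\label{prop:group}
Let $A$ be a germ. Every finite subset of $\SL_n(A)$ lies in a finitely generated subgroup $\Gamma$ with the following properties:
\begin{itemize}
\item[\bf(a)] $\Gamma$ contains $x_\alpha(A_0)$ for all $\alpha$, where $A_0$ is a model of $A$;
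\item[\bf(b)] the map $T(A)\to H^1(\Gamma,\g)$, $v\mapsto[c_v]$, is bijective.
\end{itemize}
\end{prop}

\begin{proof}
Write the given matrices as products of elementary matrices. Let $\zeta\in\cO$ be a root of unity of order $p^2-1$, and let $f\in\Z[X]$ lift the minimal polynomial of $\bar\zeta$ over $\F_p$. Choose a model $A_0$ containing the entries of the elementary matrices and the images of $\zeta$ and $f(\zeta)/p\in\cO$. Then $\zeta$ generates a copy of $\F_{p^2}$ in $A_0/pA_0$. We may suppose that $A_0$ is additively spanned by a finitely generated group of units $\Lambda$ containing $\zeta$.

Let $\Delta\subset\SL_n(A)$ be the group of diagonal matrices whose entries have ratios in $\Lambda$. Since units are $n$th powers, the simple roots map $\Delta$ onto $\Lambda^{n-1}$, with kernel of order $n$. Let $\Delta_0\subset\Delta$ be the preimage of $\langle\zeta\rangle^{n-1}$, a finite group of order prime to $p$. Let $\Gamma$ be generated by $\Delta$ and the image of $\SL_n(\Z)$. It is finitely generated and satisfies (a), so it contains the given matrices.

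We have
\begin{equation}\label{eq:trace}
\tr\bigl(x_\alpha(a)x_{-\alpha}(1)\bigr)=n+a.
\end{equation}
Traces are invariant under conjugation, so the map in (b) is injective.

For surjectivity, let $c$ be a cocycle, and let $\sigma(g)=(1+\varepsilon c(g))\bar g$ be the associated homomorphism $\Gamma\to\SL_n(k[\varepsilon])$. Changing $c$ by a coboundary, we may suppose that $c=0$ on $\Delta_0$. Then $c$ is equivariant for conjugation by $\Delta_0$.

Fix a root $\alpha$, and decompose $c(x_\alpha(a))=\sum_\beta c_\beta(a)$ into weight components, where $\beta$ is a root or zero. We claim that $c_\beta=0$ for $\beta\ne\alpha$. If not, choose a counterexample with $\langle\beta,\alpha^\vee\rangle$ minimal. The cocycle identity shows that $c_\beta$ is additive, so it factors through $A_0/pA_0$. Also
\[
c_\beta(\alpha(t)a)=\beta(\bar t)\,c_\beta(a)\quad\text{for }t\in\Delta_0.
\]
Fix $a$ with $c_\beta(a)\ne0$. The additive map $u\mapsto c_\beta(ua)$ on $\F_{p^2}$ has the form $uy_0+u^py_1$. By linear independence of characters, $\beta$ is congruent to $\alpha$ or $p\alpha$ modulo $p^2-1$ times the root lattice. Take a basis of simple roots containing $\alpha$. The coordinates of $\beta$ are $0$ or $\pm1$, and $p+1<p^2-1$. So $\beta=\alpha$, which proves the claim.

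The roots are nontrivial on $\Delta_0$, so $\sigma(\Delta)$ is diagonal, as it commutes with $\sigma(\Delta_0)$. Conjugating by a diagonal matrix congruent to $1$ modulo $\varepsilon$, we arrange that $\sigma(x_\alpha(1))=x_\alpha(1)$ for simple $\alpha$. The element $x_\alpha(1)x_{-\alpha}(-1)x_\alpha(1)$ normalizes $\Delta_0$, so its image is a monomial matrix. Multiplying out $2\times2$ matrices, this forces $\sigma(x_{-\alpha}(-1))=x_{-\alpha}(-1)$. Thus $c=0$ on the image of $\SL_n(\Z)$.

Conjugating by the Weyl group, we find $\sigma(x_\alpha(a))=x_\alpha(\phi(a))$ for a single additive map $\phi:A_0\to k[\varepsilon]$, with $\phi(1)=1$. For $t\in\Delta$ we have $\phi(\alpha(t)a)=\alpha(\sigma(t))\phi(a)$. Taking $a=1$ gives $\alpha(\sigma(t))=\phi(\alpha(t))$. Since $\alpha(\Delta)=\Lambda$ spans $A_0$, the map $\phi$ is a ring homomorphism. So $\phi(a)=\bar a+\varepsilon v(a)$ for some $v\in T(A)$, and this formula extends $\phi$ to $A$.

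Finally, for $t\in\Delta$ the diagonal matrices $\sigma(t)$ and $\phi(t)$ have the same ratios, determinant and reduction. They are equal because $p\nmid n$. Hence $c=c_v$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:conv}}\label{s63}

By Theorem \ref{thm:darboux}, we have $A=P/I$ and $\kappa\in K_2(D)$ as in Definition \ref{def:kcrit}. We consider pairs $(M,\rho)$, with $M$ a closed oriented 3-manifold and $\rho:\pi_1M\to\SL_n(A)$. The {\it class\/} of the pair is $\rho_*[M]\in H_3(\SL_n(A),\Z)$.

Dehn surgery on a knot $K$ with $\rho(K)=1$ produces a new pair with the same image and the same class. Indeed, the classifying map can be made constant near $K$, and then both classes are the image of the relative fundamental class of the knot exterior.
\smallskip

\noindent{\bf Step 1: a class which detects obstructions.}

\noindent Units of $P$ and $D$ are $n$th powers. By Lemma \ref{lem:stab}, we can represent $\kappa$ by a closed oriented surface $\Sigma$ with a homomorphism $\sigma:\pi_1\Sigma\to\SL_n(D)$, and both projections of $\sigma$ are zero in $H_2(\SL_n(P),\Z)$. Oriented bordism agrees with homology in degree $2$. So $\pr_i\circ\,\sigma$ extends to $\rho_i:\pi_1M_i\to\SL_n(P)$, for some compact oriented 3-manifold $M_i$ with boundary $\Sigma$. Reducing modulo $I$ gives a pair $(M,\rho)$, with $M=M_1\cup_\Sigma(-M_2)$.

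Let ${\rm ob}_e\in H^2(\SL_n(A),\g)$ be the class of the extension $\SL_n(A_e)\to\SL_n(A)$. On $M_i$ the representation $\rho$ lifts to $A_e$, and the two lifts differ on $\Sigma$ by $c_e$, as in \eqref{eq:diff}. So up to sign $\rho^*{\rm ob}_e$ is the Mayer--Vietoris coboundary of $[c_e]$. By \eqref{eq:cup},
\[
\int_M\rho^*\tr({\rm ob}_e\cup c_v)=\pm\int_\Sigma\tr(c_e\cup c_v)=\pm\theta_\kappa(e,v).
\]
The left side depends only on the class of $(M,\rho)$, and vanishes if $\rho$ lifts to $A_e$. Therefore every pair in this class has the property:
\begin{itemize}
\item[$(**)$] if $\rho$ lifts to a small extension of $A$, that extension splits.
\end{itemize}

Choose $\Gamma\supset\rho(\pi_1M)$ by Proposition \ref{prop:group}. Taking connected sums with copies of $S^1\times S^2$, which does not change the class, we make $\rho:\pi_1M\to\Gamma$ surjective. Then $H^1(\Gamma,\g)\subset H^1(M,\g)$.
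\smallskip

\noindent{\bf Step 2: the effect of one surgery on $H^1$.}

\noindent Suppose $H^1(\Gamma,\g)\ne H^1(M,\g)$. Then some cocycle on $\pi_1M$ is nonzero on an element of $\Ker\rho$. Represent this element by a knot $K$, with exterior $E$, meridian $\mu$, and a longitude $\lambda$. The local system $\g$ is trivial on $\partial E$. Write $(\,,)$ for the trace form. By Poincar\'e--Lefschetz duality,
\[
L=\bigl\{\bigl(c(\mu),c(\lambda)\bigr):c\in H^1(E,\g)\bigr\}\subset\g\oplus\g
\]
is Lagrangian for the form $(x,y')-(y,x')$.

Put $V=\{y:(0,y)\in L\}$, which is nonzero by the choice of $K$. The first projection of $L$ is $V^\perp$. Define a symmetric form $q$ on $V^\perp$ by $q(x,x')=(x,y')$, where $y'$ is any element with $(x',y')\in L$. Its kernel is $\{x:(x,0)\in L\}$.

Let $M'$ be the filling of $E$ along $\lambda$. Inside $H^1(E,\g)$, the spaces $H^1(M,\g)$ and $H^1(M',\g)$ are defined by $c(\mu)=0$ and $c(\lambda)=0$ respectively. Hence
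\begin{equation}\label{eq:dim}
\dim H^1(M',\g)=\dim H^1(M,\g)-\dim V+\dim\Ker q.
\end{equation}
\smallskip

\noindent{\bf Step 3: making $q$ nondegenerate.}

\noindent Let $\ell=\sum_j\pm g_j\in\Z[\Gamma]$. Its adjoint for the trace form is $\ell^*=\sum_j\pm g_j^{-1}$. Join small meridian discs of $K$ by bands, to obtain an embedded disc in $M$ whose boundary $C$ represents $\prod_j\tilde g_j\mu^{\pm1}\tilde g_j^{-1}\in\pi_1E$, where $\tilde g_j$ lifts $g_j$. Perform $+1$ surgery on the unknot $C$. This does not change $(M,\rho)$, but it changes the knot $K$. We compute the new Lagrangian.

Let $\mu_C,\lambda_C$ be the meridian and the disc longitude of $C$. Trivialize $\g$ over the disc. For $x\in\g$, intersection with the disc, weighted by $x$, defines a cocycle $d_x$ on the complement of $K\cup C$. With suitable orientations,
\[
d_x(\mu_C)=x,\quad d_x(\lambda_C)=0,\quad d_x(\mu)=0,\quad d_x(\lambda)=\pm\ell^*x.
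\]
A cocycle $c$ on $E$ has $c(\mu_C)=0$ and $c(\lambda_C)=\ell\,c(\mu)$. So $c-d_{\ell c(\mu)}$ vanishes on $\mu_C\lambda_C$, and extends over the surgery on $C$. Thus the new Lagrangian contains $(x,y\mp\ell^*\ell x)$ for each $(x,y)\in L$. By dimension, it consists of these vectors. So $V$ is unchanged, and $q$ is replaced by
\begin{equation}\label{eq:q}
q(x,x')\mp(\ell x,\ell x').
\end{equation}

The image of $\Gamma$ in $\SL_n(k)$ is finite and contains $\SL_n(\F_p)$, which acts irreducibly on $\g$. So the image of $\Z[\Gamma]$ in ${\rm End}_k(\g)$ is a finite ring, which spans ${\rm End}_k(\g)$ by Burnside's theorem. It therefore has no nonzero nilpotent ideals and no nontrivial central idempotents. By Wedderburn's theorems it equals ${\rm End}_{\F}(\g_0)$, for a finite field $\F\subset k$ and an $\F$-form $\g_0$ of $\g$.

Suppose $\Ker q\ne0$. As $p$ is odd, there is $y\in\g_0$ with $(y,y)\ne0$. Choose $f\in\g_0^*$ which does not vanish on $\Ker q$, and choose $\ell$ acting by $x\mapsto f(x)y$. Then \eqref{eq:q} is $q\mp(y,y)f\ot f$, whose kernel is $\Ker q\cap\Ker f$. Repeating this, we make $q$ nondegenerate.

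By \eqref{eq:dim}, surgery on $K$ now lowers $\dim H^1(M,\g)$. After finitely many such surgeries,
\begin{equation}\label{eq:h1}
H^1(M,\g)=H^1(\Gamma,\g)=T(A).
\end{equation}
\smallskip

\noindent{\bf Step 4: hyperbolicity, and the end of the proof.}

\noindent By Myers \cite{Myer} and Thurston's hyperbolization theorem, $M$ contains a null-homotopic knot with hyperbolic complement. Let $\mu,\lambda$ be its meridian and a longitude. By Thurston's Dehn surgery theorem \cite{Thur}, the filling along $\mu\lambda^{pj}$ is hyperbolic for large $j$. A cocycle on the exterior has $c(\mu\lambda^{pj})=c(\mu)$, so this surgery preserves \eqref{eq:h1}. It also preserves the class and the image of $\rho$. We may therefore suppose that $M$ is hyperbolic.

The representation $\bar\rho$ is absolutely irreducible. Let $R$ be the germ of $X_n(M)$ at $\bar\rho$. Then $\rho$ defines a morphism $R\to A$. By \eqref{eq:trace} its image contains the model $A_0$, so it is surjective. By \eqref{eq:h1} we have $T(A)=T(R)$. If $R\to A$ lifts to a small extension of $A$, then so does $\rho$, and the extension splits by $(**)$. Lemma \ref{lem:iso} gives $R\cong A$, which proves Theorem \ref{thm:conv}.

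\end{document}
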